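\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bF}{{\mathbb{F}}}
\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\bS}{{\mathbb{S}}}
\newcommand{\bT}{{\mathbb{T}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\can}{\mathrm{can}}
\let\sma\wedge
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}

\begin{document}

\title[A nilpotence theorem for algebraic $K$-theory]
{A nilpotence theorem for the algebraic $K$-theory of connective
commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}


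\begin{abstract}
We prove that for every connective $E_\infty$ ring spectrum $R$,
nilpotence in $K_*(R)$ is detected by the Dennis trace together with
the rational $K$-theory of the residue fields of $\pi_0R$. It follows
that positive degree torsion in the $K$-theory of any commutative ring
is nilpotent, and that all positive degree elements are nilpotent for
$R=\bS$, $MU$, $ku$, $ko$, and $\tmf$. We also prove nilpotence and
thick subcategory theorems for $K(\bS)$-modules.
\end{abstract}

\maketitle

\section{Introduction}

Trace methods and the norm residue theorem have made many algebraic
$K$-groups computable, but they have said much less about products.
One structural result is due to Blumberg and Mandell~\cite{BM}, who
extended Nishida's theorem~\cite{Nishida} on $\pi_*\bS$ by showing that
every positive degree element of $K_*(\bS)$ and of $K_*(\bZ)$ is
nilpotent. Their proof combines the known homotopy type of $TC(\bS)$
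with a vanishing theorem for the fiber of the cyclotomic trace, which
at odd primes comes from Tate--Poitou duality and Iwasawa theory.
Inputs of this kind are available for very few rings. The main theorem
of this paper is a nilpotence criterion that applies to every
connective $E_\infty$ ring spectrum, with no finiteness hypothesis.

\begin{main}\label{thm:main}
Let $R$ be a connective $E_\infty$ ring spectrum. An element
$x\in K_n(R)$ is nilpotent if and only if
\begin{enumerate}
\item[(a)] its Dennis trace is nilpotent in $THH_*(R)$, and
\item[(b)] its image is nilpotent in $K_*(k)\otimes\bQ$ for the residue
field $k$ of each prime ideal of $\pi_0R$.
\end{enumerate}
\end{main}

When $n>0$ and $\pi_0R$ is integral over $\bZ$, condition~(b) is
automatic, and the Dennis trace alone detects nilpotence. Since
$THH(\bS)\simeq\bS$, the case $R=\bS$ recovers the main theorem
of~\cite{BM} from Nishida's theorem. For ordinary rings we show that
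condition~(a) is a purely rational condition in positive degrees. This
gives the following result, which allows arbitrary singularities and
nilpotents.

\begin{main}\label{thm:rings}
Let $A$ be a commutative ring. Every torsion element of positive degree
in $K_*(A)$ is nilpotent. The same holds for every quasi-compact
quasi-separated scheme.
\end{main}

Condition~(a) can also be checked for many ring spectra whose
$K$-groups are unknown.

\begin{main}\label{thm:examples}
Every positive degree element of $K_*(R)$ is nilpotent when $R$ is
\begin{enumerate}
\item[(i)] a commutative ring that is integral over $\bZ$ and has
$R\otimes\bQ$ reduced, for example any finite commutative ring;
\item[(ii)] the group ring $\bS[G]$ of a finite abelian group; or
\item[(iii)] one of $MU$, $ku$, $ko$, and $\tmf$.
\end{enumerate}
\end{main}

Some hypothesis is necessary. Proposition~\ref{prop:sharp} exhibits a
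non-nilpotent element of $K_4(\bQ[a,b]/(a,b)^2)$ and a non-nilpotent
torsion element of $K_2(\bF_p\sma U_+)$. In particular, condition~(a)
cannot be dropped from Theorem~\ref{thm:main}. We do not know whether
condition~(b) can ever fail in positive degree.

For the sphere spectrum we prove more. The Dennis trace
$K(\bS)\to\bS$ detects nilpotence in every $K(\bS)$-algebra, by which
we mean a monoid in the homotopy category of $K(\bS)$-modules.

\begin{main}\label{thm:sphere}
For every $K(\bS)$-algebra $A$, the homogeneous elements in the kernel
of
\[
\pi_*A\longrightarrow\pi_*(A\sma_{K(\bS)}\bS)
\]
are nilpotent. Base change along the trace induces a homeomorphism
between the Balmer spectra of perfect $K(\bS)$-modules and of finite
spectra, and a bijection between their thick subcategories.
\end{main}

The theorem of~\cite{BM} on $K_*(\bS)$ is equivalent to the case
$A=K(\bS)$. One motivation for that paper was the tensor-triangulated
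geometry of non-commutative motives, where $K(\bS)$ is the endomorphism
ring of the unit~\cite{BGT}. Theorem~\ref{thm:sphere} and the
Hopkins--Smith theorem~\cite{HS} together classify the thick
subcategories of the thick subcategory generated by that unit.

Apart from~\cite{BM}, the earlier instances of these statements known
to us follow from explicit calculations or from bounds on cohomological
dimension. For example, the vanishing of the even $K$-groups of
$\bZ/p^n$ in large degrees, proved by Antieau, Krause, and
Nikolaus~\cite{AKN}, implies Theorem~\ref{thm:examples} for that ring.
We have not found any of the four theorems in the literature.

Our proofs depend on several ideas of others. The basic tool is May's
nilpotence conjecture, proved by Mathew, Naumann, and Noel~\cite{MNN}
and applied to descent in $K$-theory in~\cite{CMNN}. We use the
observation of Clausen, Mathew, and Morrow~\cite{CMM} that the
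cyclotomic Frobenius kills the periodicity class modulo $p$. They used
it to show that $TC/p$ commutes with colimits; here it forces
nilpotence. The passage from smooth to singular rings by left Kan
extension is due to Bhatt and Lurie~\cite[Appendix~A]{EHKSY}. The parity
of the Morava $K$-homology of $TC(\bS)$, which enters
Theorem~\ref{thm:sphere}, was observed in~\cite{BM}. We use no Iwasawa
theory or arithmetic duality, but we do rely on the norm residue
theorem, through the work of Clausen and Mathew~\cite{CM}.

\section{Reduction of Theorem~\ref{thm:main}}

Throughout, $K$ denotes nonconnective $K$-theory and $TC$ denotes
integral topological cyclic homology. The traces $K\to TC\to THH$ are
natural maps of $E_\infty$ ring spectra~\cite{BGT}, and $K$ and $THH$
preserve filtered colimits. We identify a (simplicial) commutative ring
with its Eilenberg--Mac\,Lane spectrum, and we take all elements of
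graded rings to be homogeneous. We write $K(h)$ for Morava $K$-theory
at an implicit prime $p$, with $K(0)=\bQ$ and $K(\infty)=\bF_p$.

For an $E_\infty$ ring spectrum $A$, an element $x\in\pi_*A$, and an
$A$-module $M$, let $M[1/x]$ be the telescope of multiplication by $x$.
This functor preserves colimits, and $M[1/x]=0$ exactly when each
element of $\pi_*M$ is killed by a power of $x$. Given a ring map
$A\to B$, we say that $x$ is \emph{nilpotent in $B$} if its image in
$\pi_*B$ is nilpotent. This is equivalent to $B[1/x]=0$, and it implies
that $M[1/x]=0$ for every $B$-module $M$.

\begin{thm}[{Mathew--Naumann--Noel~\cite[Theorem~2, Proposition~4.2]{MNN}}]
\label{thm:MNN}
Let $A$ be an $E_\infty$ ring spectrum.
\begin{enumerate}
\item[(i)] An element of $\pi_*A$ is nilpotent if it is nilpotent in
$\bQ\sma A$ and in $\bF_p\sma A$ for every prime $p$.
\item[(ii)] If some nonzero integer vanishes in $\pi_0A$, then
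$K(h)\sma A=0$ for all $p$ and all $h<\infty$.
\end{enumerate}
\end{thm}

We deduce Theorem~\ref{thm:main} from three lemmas, which treat
nilpotent extensions, localizations, and fields. They are proved in the
next section. A \emph{nilpotent extension} is a map of connective
$E_\infty$ ring spectra that is surjective on $\pi_0$ and whose kernel
on $\pi_0$ is a nilpotent ideal.

\begin{lem}\label{lem:nil}
Let $R\to R'$ be a nilpotent extension. If $x\in K_*(R)$ is nilpotent in
$K(R')$ and in $THH(R)$, then $x$ is nilpotent.
\end{lem}

For an element $f$ of a commutative ring $A$, regard $A$ as a
$\bZ[z]$-algebra by $z\mapsto f$, and put
$A_m=A\sma_{\bZ[z]}\bZ[z]/(z^m)$. This is a connective $E_\infty$ ring
spectrum with $\pi_0A_m=A/(f^m)$.

\begin{lem}\label{lem:loc}
If $x\in K_*(A)$ is nilpotent in $K(A_m)$ for all $m\geq1$, then the map
$K(A)[1/x]\to K(A[1/f])[1/x]$ is an equivalence.
\end{lem}

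\begin{lem}\label{lem:field}
Let $k$ be a field. If $x\in K_*(k)$ is nilpotent in $\bQ\sma K(k)$,
then $x$ is nilpotent.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from
Lemmas~\ref{lem:nil}--\ref{lem:field}]
The conditions are clearly necessary. Suppose that $x$ satisfies (a)
and~(b) but is not nilpotent. By naturality of the trace, $x$ is
nilpotent in $THH(R')$ for every $E_\infty$ $R$-algebra $R'$. So for any
nilpotent extension $R'\to R''$ of $R$-algebras, Lemma~\ref{lem:nil}
shows that $x$ is nilpotent in $K(R')$ as soon as it is nilpotent in
$K(R'')$.

In particular, $x$ is not nilpotent in $K(\pi_0R)$. Since $K$ preserves
filtered colimits, Zorn's lemma provides an ideal $I\subset\pi_0R$ that
is maximal among those for which $x$ is not nilpotent in
$K(\pi_0R/I)$. Let $A=\pi_0R/I$. Then $A\neq0$, and $x$ is nilpotent in
$K(A/(f))$ for every nonzero $f\in A$.

If $f\neq0$ and $f^2=0$, then $A\to A/(f)$ is a nilpotent extension and
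$x$ is nilpotent in $K(A)$, a contradiction. Hence $A$ is reduced. Now
let $f$ be any nonzero element. Then $f^m\neq0$, so $x$ is nilpotent in
$K(A/(f^m))$ and therefore in $K(A_m)$. By Lemma~\ref{lem:loc},
\begin{equation}\label{eq:generic}
K(A[1/f])[1/x]\simeq K(A)[1/x]\neq0.
\end{equation}
If $fg=0$ with $g\neq0$, then $A[1/f]$ is an $A/(g)$-algebra, which
contradicts~\eqref{eq:generic}. So $A$ is a domain, and its fraction
field $k$ is a residue field of $\pi_0R$. Taking the colimit
of~\eqref{eq:generic} over the nonzero $f$ gives $K(k)[1/x]\neq0$. This
contradicts (b) and Lemma~\ref{lem:field}.
\end{proof}

\section{Proof of Lemmas~\ref{lem:nil}, \ref{lem:loc}, and~\ref{lem:field}}

We begin with Lemma~\ref{lem:nil}. Write $\bT$ for the circle group and
$H(R)$ for $\bQ\sma THH(R)$, the Hochschild homology of $\bQ\sma R$ over
$\bQ$. The trace gives a ring map
$K(R)\to THH(R)^{h\bT}\to H(R)^{h\bT}$.

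\begin{thm}[Dundas--Goodwillie--McCarthy~\cite{DGM},
Goodwillie~\cite{Good85,Good86}]\label{thm:DGM}
Let $R\to R'$ be a nilpotent extension, and let $F$ be the fiber of
$K(R)\to K(R')$.
\begin{enumerate}
\item[(i)] The trace identifies $F$ with the fiber of $TC(R)\to TC(R')$.
\item[(ii)] The trace identifies $\bQ\sma F$ with the fiber of
$H(R)^{h\bT}\to H(R')^{h\bT}$.
\item[(iii)] The map $H(R)^{t\bT}\to H(R')^{t\bT}$ is an equivalence.
\end{enumerate}
\end{thm}

For (ii) and (iii) in the generality of connective ring spectra,
see~\cite{Raskin} and~\cite[\S3]{LT}. Because the traces are
multiplicative, the identifications in (i) and (ii) are equivalences of
$K(R)$-modules.

Let $t$ generate $\pi_{-2}\bZ^{h\bT}$. For any $\bZ$-module $Y$ with a
$\bT$-action, there are a cofiber sequence and an equivalence
\begin{equation}\label{eq:t}
\Sigma^{-2}Y^{h\bT}\xrightarrow{\ t\ }Y^{h\bT}\longrightarrow Y,
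\qquad Y^{t\bT}\simeq Y^{h\bT}[1/t];
\end{equation}
see \cite[IV.4.12]{NS} and \cite[2.11]{CMM}. The following proposition
is the key step.

\begin{prop}\label{prop:tc}
Let $R$ be a connective $E_\infty$ ring spectrum. An element of
$\pi_*(\bF_p\sma TC(R))$ that is nilpotent in $\bF_p\sma THH(R)$ is
nilpotent.
\end{prop}

\begin{proof}
For a spectrum $Y$, let $Y^{\triv}$ be the associated trivial cyclotomic
spectrum, and let $X=\bF_p^{\triv}\sma THH(R)$. The natural map
\[
Y\sma TC(R)\longrightarrow TC(Y^{\triv}\sma THH(R))
\]
is an equivalence for $Y=\bS$. Since $TC/p$ preserves colimits of
connective cyclotomic spectra~\cite[2.7]{CMM}, it is a mod $p$
equivalence for all connective $Y$. For $Y=\bF_p$ both sides are
$\bF_p$-modules, so we obtain an equivalence of rings
$\bF_p\sma TC(R)\simeq TC(X)$ over $X$.

By~\cite[II.4]{NS}, $TC(X)$ is the equalizer of the two ring maps
\[
\can,\ \varphi\colon X^{h\bT}\longrightarrow X^{t\bT}.
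\]
The map $\can$ inverts $t$. On the other hand $\varphi(t)=0$, because
this already holds for $\bF_p^{\triv}$ \cite[2.10]{CMM}.

Let $x\in\pi_*TC(X)$ be nilpotent in $X$. After replacing $x$ by a power,
we may assume that it maps to zero in $\pi_*X$. By~\eqref{eq:t}, its image
$x'\in\pi_*X^{h\bT}$ has the form $ty$. Then
\[
\can(x')=\varphi(x')=\varphi(t)\varphi(y)=0,
\]
so $t^jx'=0$ for some $j$. Hence $(x')^{j+1}=y^jt^jx'=0$. Thus $x$ is
nilpotent in each of the three corners of the pullback
$TC(X)\simeq X^{h\bT}\times_{X^{t\bT}\times X^{t\bT}}X^{t\bT}$, and so
$TC(X)[1/x]=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nil}]
Replacing $x$ by a power, we may assume that its Dennis trace is zero.
With $F$ as in Theorem~\ref{thm:DGM}, we have $K(R)[1/x]\simeq F[1/x]$
because $K(R')[1/x]=0$. By Theorem~\ref{thm:MNN}(i), it suffices to show
that $\bF_p\sma F[1/x]$ and $\bQ\sma F[1/x]$ vanish.

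By Theorem~\ref{thm:DGM}(i), $\bF_p\sma F$ is a module over
$\bF_p\sma TC(R)$, and $x$ is nilpotent in this ring by
Proposition~\ref{prop:tc}. So $\bF_p\sma F[1/x]=0$.

Let $Y$ be the fiber of $H(R)\to H(R')$. By parts (ii) and (iii) of
Theorem~\ref{thm:DGM}, $\bQ\sma F\simeq Y^{h\bT}$ and $Y^{t\bT}=0$. By
\eqref{eq:t}, every element of $\pi_*Y^{h\bT}$ is then killed by a power
of $t$. Also by~\eqref{eq:t}, the image of $x$ in $\pi_*H(R)^{h\bT}$ is a
multiple of $t$. So $\bQ\sma F[1/x]=0$.
\end{proof}

For Lemma~\ref{lem:loc}, put $P=\bZ[z]$ and $P_m=P/(z^m)$. Let $D^b(P_m)$
be the bounded derived $\infty$-category of finitely generated
$P_m$-modules, and let $\Perf_z(P)$ be the $\infty$-category of perfect
$P$-modules that vanish on inverting $z$. The next fact is well known;
we recall the proof.

\begin{prop}\label{prop:supports}
Restriction of scalars gives a $\Perf(P)$-linear equivalence
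$\colim_mD^b(P_m)\simeq\Perf_z(P)$.
\end{prop}

\begin{proof}
Since $P$ is regular, both sides are generated under shifts and
extensions by the finitely generated modules that are killed by a power
of $z$. It therefore suffices to show that
\[
\colim_{m\geq l}\RHom_{P_m}(M,N)\longrightarrow\RHom_P(M,N)
\]
is an equivalence for finitely generated $P_l$-modules $M$ and $N$. We have
\[
\RHom_P(M,N)\simeq\RHom_{P_m}(M,\RHom_P(P_m,N)).
\]
The complex $\RHom_P(P_m,N)$ has cohomology $N$ in degrees $0$ and $1$.
Passing from $m$ to $m+1$ induces the identity in degree $0$ and
multiplication by $z$ in degree $1$. Since $z^lN=0$, the contribution of
the degree $1$ term vanishes in the colimit.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
Tensoring the exact sequence $\Perf_z(P)\to\Perf(P)\to\Perf(P[1/z])$
with $\Perf(A)$ over the rigid category $\Perf(P)$ gives another exact
sequence. By Proposition~\ref{prop:supports}, the fiber of
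$K(A)\to K(A[1/f])$ is therefore the $K(A)$-module
\[
\colim_m K\bigl(\Perf(A)\otimes_{\Perf(P)}D^b(P_m)\bigr).
\]
The category $D^b(P_m)$ is a module over $\Perf(P_m)$, and
$\Perf(A)\otimes_{\Perf(P)}\Perf(P_m)\simeq\Perf(A_m)$. So the
$K(A)$-module structure on the $m$-th term is restricted from a
$K(A_m)$-module structure. Each term, and hence the colimit, vanishes on
inverting $x$.
\end{proof}

For Lemma~\ref{lem:field} we use the following form of the
Quillen--Lichtenbaum theorem. Here $L_1$ is localization at $KU$, which
is a smashing localization.

\begin{thm}[{Clausen--Mathew~\cite[1.1, 1.2]{CM}}]\label{thm:QL}
Let $A$ be a commutative ring of finite Krull dimension and let $p$ be a
prime. Suppose that there is a common finite bound on the virtual mod $p$
cohomological dimensions of the residue fields of characteristic
$\neq p$ and on $\dim_k\Omega^1_k$ for the residue fields $k$ of
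characteristic $p$. Let $F$ be the fiber of $K(A)\to TC(A)$. Then
$F\to L_1F$ is an isomorphism on $p$-local homotopy groups in all
sufficiently large degrees.
\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem:field}]
Since $K_0(k)=\bZ$ and the negative $K$-groups of $k$ vanish, we may
assume that $x$ has positive degree. Replacing $x$ by a power, we may
assume that it is torsion. Since $K$ preserves filtered colimits, we may
assume that $k$ is finitely generated. Some nonzero integer now vanishes
in the $E_\infty$ ring spectrum $K(k)[1/x]$, so it suffices to show that
$(K(k)/p)[1/x]=0$ for every $p$. Note that inverting $x$ kills every
module whose homotopy groups are bounded above.

If $k$ has characteristic $p$, then $\pi_i(K(k)/p)$ embeds in
$\Omega^i_k$ by the theorem of Geisser and Levine~\cite{GL}. These groups
vanish for large $i$, and we are done. Otherwise $TC(k)/p=0$ and $k$ has
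finite virtual mod $p$ cohomological dimension. Theorem~\ref{thm:QL} then
gives
\[
(K(k)/p)[1/x]\simeq(L_1K(k)/p)[1/x]\simeq L_1\bigl(K(k)[1/x]\bigr)/p,
\]
which is zero by Theorem~\ref{thm:MNN}(ii).
\end{proof}

\section{Reduction of Theorems~\ref{thm:rings} and~\ref{thm:examples}}

Both theorems follow once we verify the conditions of
Theorem~\ref{thm:main}. For condition~(a) we need two lemmas, proved in
the next section. The first treats characteristic $p$, and the second
lets us descend from characteristic $p$.

\begin{lem}\label{lem:charp}
Let $B$ be a simplicial commutative $\bF_p$-algebra. Every positive degree
element of $K_*(B)$ is nilpotent in $THH(B)$.
\end{lem}

\begin{lem}\label{lem:descent}
Let $R\to\bF_p$ be a map of connective $E_\infty$ ring spectra such that
$\bF_p\sma_R\bF_p$ has only finitely many nonzero homotopy groups. If $M$
is a $THH(R)$-module with $M\sma_{THH(R)}THH(\bF_p)=0$, then
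$M\sma_R\bF_p=0$.
\end{lem}

\begin{prop}\label{prop:rational}
Let $A$ be a commutative ring and let $x\in K_*(A)$ have positive degree.
Then $THH(A)[1/x]$ is a rational spectrum.
\end{prop}

\begin{proof}
Let $M=THH(A)[1/x]$. Since $THH$ preserves pushouts of $E_\infty$ ring
spectra,
\[
M\sma_{THH(\bZ)}THH(\bF_p)\simeq THH(A\sma_{\bZ}\bF_p)[1/x],
\]
and this vanishes by Lemma~\ref{lem:charp}. Lemma~\ref{lem:descent} for
$R=\bZ$ gives $M/p=0$ for every $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rings}]
Let $x\in K_*(A)$ be torsion of positive degree. Then $THH(A)[1/x]$ is
torsion, and it is rational by Proposition~\ref{prop:rational}, so it
vanishes. This is condition~(a), and condition~(b) is trivial. For a
quasi-compact quasi-separated scheme, it follows that $K(-)[1/x]$ vanishes
on each affine open and hence on each quasi-compact open subset of an
affine open. Now apply the Mayer--Vietoris property inductively to a
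finite affine cover.
\end{proof}

We will use the classical fact that
\begin{equation}\label{eq:pd}
y^p=0\quad\text{for all $y\in\pi_nB$ with $n>0$}
\end{equation}
when $B$ is a simplicial commutative $\bF_p$-algebra. The universal
example is the fundamental class in the Pontryagin ring
$H_*(K(\bZ,n);\bF_p)$, where \eqref{eq:pd} follows from Cartan's
calculation~\cite{Cartan}.

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Let $x\in K_n(R)$ with $n>0$. In every case $\pi_0R$ is integral over
$\bZ$, so each residue field $k$ is a union of finite fields or of number
fields. By the calculations of Quillen~\cite{Quillen} and
Borel~\cite{Borel}, $K_{2n}(k)\otimes\bQ=0$. This proves condition~(b).
It remains to show that $M=THH(R)[1/x]$ vanishes.

In case~(i), Proposition~\ref{prop:rational} gives $M\simeq H(R)[1/x]$.
The ring $R\otimes\bQ$ is a filtered colimit of finite \'etale
$\bQ$-algebras, so $H(R)$ is concentrated in degree zero and $M=0$.

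In case~(ii), $H(R)\simeq\bQ[G]$ is concentrated in degree zero, and
$\bF_p\sma THH(R)$ is the simplicial commutative $\bF_p$-algebra
$HH(\bF_p[G]/\bF_p)$. So $M=0$ by \eqref{eq:pd} and
Theorem~\ref{thm:MNN}(i).

In case~(iii), $\pi_*R\otimes\bQ$ is a polynomial algebra on generators of
positive even degree. Hence $\pi_*H(R)$ is its algebra of differential
forms, and the circle action induces the de Rham differential. The trace
of $x$ lifts to $H(R)^{h\bT}$, so it is a closed form. Its $0$-form
component is a homogeneous polynomial of positive degree with zero
differential, and so it vanishes. The trace of $x$ therefore lies in the
ideal generated by the odd degree classes, which shows that
$\bQ\sma M=0$. For $R=MU$ this finishes the proof, because
$THH(MU)\simeq MU\sma SU_+$ \cite{BCS} has torsion-free homotopy groups.

For $R=ku$, $ko$, or $\tmf$, Theorem~\ref{thm:MNN}(i) reduces us to showing
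that $\bF_p\sma M=0$ for each $p$. There are a finite $p$-local spectrum
$W$ and a complex orientable $R$-algebra $B$ with $R\sma W\simeq B$ as
$R$-modules and $\pi_*B=\bZ_{(p)}[b_1,\dots,b_d]$. For $ku$ and $ko$, take
$B=ku_{(p)}$ and $d=1$, using Wood's theorem for $ko$. For $\tmf$, take
$d=2$, and let $B$ be the $p$-localization of $\tmf_1(3)$, $\tmf_1(2)$, or
$\tmf$ according as $p=2$, $p=3$, or $p\geq5$ \cite{Mathew}.

It follows that $\bF_p=B/(p,b_1,\dots,b_d)$ is a perfect
$R_{(p)}$-module, so Lemma~\ref{lem:descent} applies to $R$. The group
$K_n(\bF_p)$ is finite of order prime to $p$, so $x$ maps to zero in
$THH_n(\bF_p)$. The lemma now gives $M\sma_R\bF_p=0$.

Finally we use that $R$ is an fp-spectrum in the sense of Mahowald and
Rezk~\cite{MR}. Away from the origin of $\Spec(\pi_*B/p)$, the formal group
of $B$ is multiplicative or comes from an elliptic curve, and it has
height at most $d$. So $\pi_*B/(p,v_1,\dots,v_d)$ is finite. If $V'$ is a
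finite $p$-local spectrum of type $d+1$, then the finitely generated
module $B_*V'$ is killed by a power of $(p,v_1,\dots,v_d)$, and so it is
finite. Thus $V=W\sma V'$ has nonzero mod $p$ homology, and
$\pi_*(R\sma V)$ is a finite $p$-group. The $R$-module $R\sma V$ is then a
finite extension of suspensions of $\bF_p$, so
$M\sma V\simeq M\sma_R(R\sma V)=0$. The K\"unneth theorem gives
$\bF_p\sma M=0$.
\end{proof}

We close the section with the two examples mentioned in the introduction.

\begin{prop}\label{prop:sharp}
\leavevmode
\begin{enumerate}
\item[(i)] For $A=\bQ[a,b]/(a,b)^2$, the group $K_4(A)$ contains an element
that is not nilpotent.
\item[(ii)] For $R=\bF_p\sma U_+$, where $U$ is the infinite unitary group,
the group $K_2(R)$ contains an element of order $p$ that is not nilpotent.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The normalized Hochschild chain $a\otimes a\otimes b\otimes b$ is a
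cycle. Its image under Connes' operator is
\[
c=1\otimes(aabb-abba+bbaa-baab),
\]
where we write tensors as words. This is a cycle in the negative cyclic
complex of $A$ relative to $\bQ$. By Theorem~\ref{thm:DGM}(ii), a nonzero
multiple of $c$ is the trace of an element of $K_4(A)$.

Consider the ring map $\pi_*H(A)\to\Tor^A_*(\bQ,\bQ)$. The target is the
shuffle algebra on $a$ and $b$, dual to the tensor algebra on primitive
classes $\alpha$ and $\beta$ of degree one. The classes $\alpha^2$ and
$\beta^2$ are primitive, so $\exp(\alpha^2)\exp(\beta^2)$ is grouplike.
Pairing with it is an ungraded ring homomorphism to $\bQ$ that sends $c$
to $\pm1$. So $c$ is not nilpotent.

(ii) Let $x$ be the image of a generator of $\pi_2BU$ under
$BU\to BGL_1R\to\Omega^\infty K(R)$. Since
$\pi_2BGL_1R\cong\pi_1R\cong\bF_p$, we have $px=0$. The composite
\[
\Sigma^\infty_+BU\longrightarrow K(\Sigma^\infty_+U)\longrightarrow
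THH(\Sigma^\infty_+U)\simeq\Sigma^\infty_+LBU
\]
is the inclusion of the constant loops~\cite{BHM}. So the ring map
\[
K(R)\longrightarrow THH(\bF_p)\sma LBU_+\longrightarrow\bF_p\sma BU_+
\]
sends $x$ to a nonzero element of the polynomial ring $H_*(BU;\bF_p)$.
\end{proof}

\section{Proof of Lemmas~\ref{lem:charp} and~\ref{lem:descent}}

We first recall what we need about $THH$ in characteristic $p$. Write
$TC^-=THH^{h\bT}$. By \cite[IV.4]{NS},
\[
THH_*(\bF_p)=\bF_p[\mu],\qquad TC^-_*(\bF_p)=\bZ_p[u,v]/(uv-p),
\]
where $\mu$ and $u$ have degree $2$, the class $u$ maps to $\mu$, and $v$
becomes a unit in $THH(\bF_p)^{t\bT}$. The cyclotomic Frobenius
$\varphi\colon THH\to THH^{tC_p}$ sends $\mu$ to a unit. For a commutative
$\bF_p$-algebra $C$, there is a natural cofiber
sequence~\cite[6.7]{BMS}
\begin{equation}\label{eq:u}
\Sigma^2TC^-(C)\xrightarrow{\ u\ }TC^-(C)\longrightarrow HH(C/\bF_p)^{h\bT}.
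\end{equation}
When $C$ is smooth, the fiber of $\varphi$ is bounded above
(see \cite[6.6]{Hesselholt} and \cite[8.18]{BMS}), and so $\varphi$
induces an equivalence
\begin{equation}\label{eq:segal}
THH(C)[1/\mu]\simeq THH(C)^{tC_p}.
\end{equation}

Fix a simplicial commutative $\bF_p$-algebra $B$. For a functor $\Phi$ on
smooth $\bF_p$-algebras, let
\[
L\Phi=\colim_{C\to B}\Phi(C),
\]
where $C$ runs over the smooth $\bF_p$-algebras with a map to $B$. The
indexing $\infty$-category has finite coproducts and so is sifted. In
particular, colimits of $E_\infty$ ring spectra over it are computed in
spectra. Since $THH$ preserves sifted colimits, $L\,THH\simeq THH(B)$. The
theorem of Bhatt and Lurie~\cite[A.0.6]{EHKSY} states that
$LK\simeq\tau_{\geq0}K(B)$.

\begin{proof}[Proof of Lemma~\ref{lem:charp}]
Let $x\in K_n(B)=\pi_nLK$ with $n>0$. Let $x'$ and $\bar x$ be its images
in $\pi_nL\,TC^-$ and in $THH_n(B)$.

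For smooth $C$, the spectrum $K(C)$ is connective, so the ring map
$K(C)\to HH(C/\bF_p)^{h\bT}$ factors naturally through the connective
cover of its target. The ring $HH(C/\bF_p)=\bT\otimes C$ is a simplicial
commutative $\bF_p$-algebra with a $\bT$-action. The forgetful functor
from simplicial commutative $\bF_p$-algebras to connective $E_\infty$
$\bF_p$-algebras preserves limits and colimits~\cite[25.1.2.2]{SAG}.
Hence $\tau_{\geq0}(HH(C/\bF_p)^{h\bT})$ is naturally a simplicial
commutative $\bF_p$-algebra, and so is its colimit over $C\to B$.
By~\eqref{eq:pd}, $x^p$ maps to zero in this colimit, and hence in
$L(HH(-/\bF_p)^{h\bT})$. The colimit of the sequences~\eqref{eq:u} now
shows that
\[
(x')^p=uy
\]
for some $y\in\pi_*L\,TC^-$. In particular $\bar x^p=\mu\bar y$, where
$\bar y$ is the image of $y$ in $THH_*(B)$.

There are two natural ring maps from $TC^-$ to $THH^{tC_p}$,
\[
\alpha\colon THH^{h\bT}\to THH^{t\bT}\to THH^{tC_p},\qquad
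\beta\colon THH^{h\bT}\to THH\xrightarrow{\varphi}THH^{tC_p}.
\]
By the equalizer description of $TC$, they are naturally homotopic after
restriction to $TC$, and hence after restriction to $K$. The ring
$\pi_*THH(\bF_p)^{tC_p}$ is an $\bF_p$-algebra in which $\alpha(v)$ is a
unit, so $uv=p$ forces $\alpha(u)=0$. Passing to colimits, we find
\[
\varphi(\bar x^p)=\beta((x')^p)=\alpha((x')^p)=\alpha(u)\alpha(y)=0
\]
in $\pi_*L(THH^{tC_p})$. By~\eqref{eq:segal}, $\varphi$ identifies this
ring with $THH_*(B)[1/\mu]$. So $\mu^j\bar x^p=0$ for some $j$, and
\[
\bar x^{p(j+1)}=\bar y^j\mu^j\bar x^p=0.\qedhere
\]
\end{proof}

The base change formula in the next proof is standard; closely related
formulas are used by Greenlees~\cite{Greenlees}.

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
Write $k=\bF_p$ and $\Lambda=k\sma_Rk\simeq R\sma_{R\sma R}(k\sma k)$. There
are equivalences of $E_\infty$ ring spectra
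\[
THH(R)\sma_Rk\simeq R\sma_{R\sma R}k\simeq\Lambda\sma_{k\sma k}k.
\]
They make $THH(R)\sma_Rk$ a $\Lambda$-algebra. Base change along the
multiplication $\Lambda\to k$ gives an equivalence of $THH(R)$-algebras
\[
(THH(R)\sma_Rk)\sma_\Lambda k\simeq k\sma_{k\sma k}k=THH(k).
\]
So $N=M\sma_Rk$ is a $\Lambda$-module with
$N\sma_\Lambda k\simeq M\sma_{THH(R)}THH(k)=0$. Since $\pi_0\Lambda=k$, the
finite Postnikov tower of $\Lambda$ builds it, as a $\Lambda$-module, from
wedges of suspensions of $k$. Hence $N\simeq N\sma_\Lambda\Lambda=0$.
\end{proof}

\section{Reduction of Theorem~\ref{thm:sphere}}

For this section and the next, let $T$ be a $K(\bS)$-module with
\[
T\sma_{K(\bS)}\bS=0,
\]
and write $T(M)=T\sma_{K(\bS)}M$ for a $K(\bS)$-module $M$. We will show
that $T$ is acyclic for every Morava $K$-theory. We treat $TC(\bS)$ and the
fiber of the cyclotomic trace separately, using the following two lemmas.

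\begin{lem}\label{lem:odd}
Let $0\leq h\leq\infty$, and let $E\to\bS$ be a map of $E_\infty$ ring
spectra whose fiber $I$ has $K(h)_*I$ concentrated in odd degrees. If $M$
is an $E$-module with $M\sma_E\bS=0$, then $K(h)\sma M=0$.
\end{lem}

\begin{lem}\label{lem:fiber}
Let $F$ be the fiber of $K(\bS)\to TC(\bS)$. If
$K(1)\sma T(TC(\bS))=0$, then $K(h)\sma T(F)=0$ for $1\leq h\leq\infty$.
\end{lem}

\begin{prop}\label{prop:acyclic}
We have $K(h)\sma T=0$ for all $p$ and all $0\leq h\leq\infty$.
\end{prop}

\begin{proof}
The map $K(\bS)\to K(\bZ)$ is a rational equivalence~\cite{Waldhausen}, so
by Borel's calculation the fiber of $K(\bS)\to\bS$ has its rational
homotopy in odd degrees. Lemma~\ref{lem:odd} with $E=K(\bS)$ settles the
case $h=0$.

Let $h\geq1$. The fiber of $TC(\bS)\to\bS$ is $p$-adically equivalent to
$\Sigma\mathbb{C}P^\infty_{-1}$ \cite{BHM}. As observed in~\cite{BM}, the
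Thom isomorphism then shows that its $K(h)$-homology is concentrated in
odd degrees. Since $T(TC(\bS))\sma_{TC(\bS)}\bS\simeq T(\bS)=0$,
Lemma~\ref{lem:odd} gives $K(h)\sma T(TC(\bS))=0$ for all
$1\leq h\leq\infty$. Now apply Lemma~\ref{lem:fiber} and the fiber sequence
$T(F)\to T\to T(TC(\bS))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $x\in\pi_*A$ map to zero in $\pi_*(A\sma_{K(\bS)}\bS)$. Multiplication
by $x$ is a map of $K(\bS)$-modules, and its telescope $T=A[1/x]$ satisfies
$T\sma_{K(\bS)}\bS=0$. By Proposition~\ref{prop:acyclic}, $x$ is nilpotent
in $K(h)_*A$ for all $p$ and all $0\leq h\leq\infty$. The nilpotence
theorem~\cite{DHS}, in the form~\cite[Theorem~3]{HS}, says that $x$ is then
nilpotent in $A_{(p)}$ for every $p$. So $T=0$ and $x$ is nilpotent.

Next let $f\colon X\to Y$ be a map of perfect $K(\bS)$-modules that becomes
null after base change to $\bS$. Let $A$ be the free associative
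$K(\bS)$-algebra on the module of maps from $X$ to $Y$. Then $f$ defines an
element of $\pi_0A$ in the kernel above, and its nilpotence says that some
smash power of $f$ over $K(\bS)$ is null.

By a theorem of Balmer~\cite[1.3]{Balmer18}, a tensor-triangulated functor
out of a rigid category that detects smash nilpotence of maps induces a
surjection on Balmer spectra. So the map from the spectrum of finite
spectra to the spectrum of $\Perf(K(\bS))$ is surjective. The unit
$\bS\to K(\bS)$ provides a continuous left inverse, so this map is a
homeomorphism. Both categories are rigid and generated by their units, so
all of their thick subcategories are radical tensor ideals. These are
classified by the spectrum~\cite[4.10]{Balmer05}.
\end{proof}

\section{Proof of Lemmas~\ref{lem:odd} and~\ref{lem:fiber}}

\begin{proof}[Proof of Lemma~\ref{lem:odd}]
Choose an $A_\infty$ structure on $K(h)$ \cite{Robinson}, and consider the
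$(K(h)\sma E)$-module $N=K(h)\sma I$. The unit splits the augmentation, so
the cofiber of $\bS\to E$ is equivalent to $I$. The skeleta of the bar
resolution therefore filter the $E$-module $\bS$, starting from $E$, with
$s$-th quotient $E\sma(\Sigma I)^{\sma s}$.

An element of $\pi_dN$, with $d$ odd, gives an $E$-module map
$\Sigma^dE\to N$. The successive obstructions to extending it over
$\Sigma^d\bS$ lie in the groups
\[
[\Sigma^{d-1}(\Sigma I)^{\sma s},N]\cong
\Hom_{K(h)_*}\bigl(K(h)_*(\Sigma^{d-1}(\Sigma I)^{\sma s}),\pi_*N\bigr),
\qquad s\geq1,
\]
of degree zero homomorphisms. By the K\"unneth theorem the source is
concentrated in even degrees, while the target is concentrated in odd
degrees. So the extension exists, and it induces a map of
$(K(h)\sma E)$-modules $\Sigma^dK(h)\to N$, where $E$ acts on the source
through $\bS$.

Applying this to a $K(h)_*$-basis of $\pi_*N$ shows that $N$ is equivalent
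as an $E$-module to a wedge of suspensions of $K(h)$. Hence
$K(h)\sma(M\sma_EI)$ is a wedge of suspensions of
$K(h)\sma(M\sma_E\bS)=0$. The result follows from the fiber sequence
$M\sma_EI\to M\to M\sma_E\bS$.
\end{proof}

For Lemma~\ref{lem:fiber} at height one we need \'etale hyperdescent.

\begin{thm}[{Clausen--Mathew~\cite[1.11]{CM}}]\label{thm:hyper}
Let $X$ be a quasi-compact quasi-separated scheme of finite Krull dimension
whose residue fields have bounded virtual mod $p$ cohomological dimension.
Every localizing invariant of $\Perf(X)$-linear categories with values in
$L_h^f$-local spectra, for some finite $h$, defines an \'etale hypersheaf
on $X$.
\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem:fiber}]
By Theorem~\ref{thm:DGM}(i), $F$ is equivalent as a $K(\bS)$-module to the
fiber of $K(\bZ)\to TC(\bZ)$.

Suppose first that $2\leq h\leq\infty$. Let $G$ be the $p$-localization of
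the fiber of $F\to L_1F$. By Theorem~\ref{thm:QL}, the homotopy groups of
$G$ are bounded above. Since $K(\bS)$ is connective, $G$ is the colimit of
the modules $\tau_{\geq-m}G$, each of which is a finite extension of
modules restricted along $K(\bS)\to\pi_0K(\bS)=\bZ$. This ring map factors
through the trace $K(\bS)\to\bS$, and $T(M)\simeq T(\bS)\sma M=0$ for every
module $M$ restricted from $\bS$. So $T(G)=0$. We also have
$K(h)\sma L_1F=0$, and therefore $K(h)\sma T(F)=0$.

Now let $h=1$, and for a commutative ring $B$ put
\[
\Phi(B)=K(1)\sma T(K(B)).
\]
Since $F$ is a $K(\bZ)$-module, it suffices to show that $\Phi(\bZ)=0$.
Since $TC(\bZ)$ is a $TC(\bS)$-algebra, the hypothesis gives
$K(1)\sma T(TC(\bZ))=0$. By the work of Hesselholt and Madsen~\cite{HM},
the maps
\[
K(\bZ_p)\longrightarrow TC(\bZ_p)\longleftarrow TC(\bZ)
\]
are $p$-adic equivalences in nonnegative degrees, and so they are
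$K(1)$-equivalences. Thus $\Phi(\bZ_p)=0$, and hence
$\Phi(\overline{\bQ}_p)=0$.

Let $\mathcal{O}$ be a strict henselization of $\bZ[1/p]$ at any point, and
choose an embedding $\mathcal{O}\to\overline{\bQ}_p$. By the rigidity
theorems of Gabber~\cite{Gabber} and Suslin~\cite{Suslin}, it induces a mod
$p$ equivalence on connective $K$-theory. So $\Phi(\mathcal{O})=0$. Since
$\Phi$ preserves filtered colimits, this says that all of its \'etale stalks
on $\Spec\bZ[1/p]$ vanish.

The functor $\Phi$ comes from a localizing invariant with values in
$K(1)$-modules, which are $L_1^f$-local. By Theorem~\ref{thm:hyper} it is a
hypersheaf, and so $\Phi(\bZ[1/p])=0$. Finally, the fiber of
$K(\bZ)\to K(\bZ[1/p])$ is $K(\bF_p)$, which is $p$-adically an
Eilenberg--Mac\,Lane spectrum and hence $K(1)$-acyclic. We conclude that
$\Phi(\bZ)=0$.
\end{proof}

\end{document}
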